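\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\sing}{\mathrm{s}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
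\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Extended States in Random Magnetic Fields]
{Extended States for Pauli and Dirac Operators in Random Magnetic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Weyl operators
\[
H_\omega=\sigma\cdot(-i\nabla-A_\omega)+V_\omega
\]
in $L^2(\bbR^3)^2$. The magnetic field $\curl A_\omega$ and the Hermitian matrix potential
$V_\omega$ are stationary ergodic random fields of arbitrary strength. For bounded Borel sets
$I\subset\bbR$ we prove
\[
\cT\big(\sigma_jE^{\ac}_H(I)\big)=\frac{b_j}{4\pi^2}\,|I|,\qquad
\cT\big(\sigma_jE^{\sing}_H(I)\big)=0,\qquad j\in\{1,2,3\}.
\]
Here $b$ is the mean magnetic field, $\cT$ is the trace per unit volume, and $E_H^{\ac}$,
$E_H^{\sing}$ are the absolutely continuous and singular parts of the spectral measure.
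If $b\neq0$, the absolutely continuous spectrum of $H_\omega$ is therefore almost surely
all of $\bbR$, with density of states at least $|b|/(4\pi^2)$. This bound is sharp.

As a consequence, the three-dimensional Pauli and Dirac operators with a random magnetic field
of nonzero mean have absolutely continuous spectrum at all energies, for every strength of the
disorder. We also obtain absolutely continuous surface spectrum for disordered Hall insulators
in every dimension $d\geq2$.
\end{abstract}

\maketitle
{\scriptsize\tableofcontents}

\section{Introduction}\label{s1}

This paper shows that an electron in a three-dimensional random magnetic field with nonzero mean
has extended states at all energies, however strong the disorder is. The proof adapts the trace
computation by which Gesztesy and Waurick \cite{GW16} established the index formula of Callias
\cite{Ca78}. We combine it with a new fact about covariant operators with singular spectrum.

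The \emph{extended states problem} asks for absolutely continuous spectrum of an ergodic random
operator in Euclidean space, with disorder that does not decay and that fluctuates in all
directions. Its best known instance, the Anderson model at weak disorder
\cite[Problem~1]{Si00}, is not treated here. We solve the problem for the Weyl, Pauli, and Dirac
operators with a magnetic field of nonzero mean.

To state the result, let $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ be the Pauli matrices and let
$Q=[0,1)^3$.

\begin{hypothesis}\label{h1.1}
Let $\{T_y\}_{y\in\bbZ^3}$ be an ergodic, measure preserving action on a probability space
$(\Omega,\bbP)$. Suppose that $B_\omega(x)\in\bbR^3$ and
$V_\omega(x)=V_\omega(x)^*\in\bbC^{2\times2}$ are jointly measurable in $(\omega,x)$ and
stationary,
\[
B_{T_y\omega}(x)=B_\omega(x+y),\quad V_{T_y\omega}(x)=V_\omega(x+y),\quad
x\in\bbR^3,\ y\in\bbZ^3.
\]
In addition, assume the following: \\[1mm]
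$(i)$ $B_\omega\in C^\infty(\bbR^3;\bbR^3)$, $\Div B_\omega=0$, and
$\beta\coloneqq\sup_{\omega,x}|B_\omega(x)|<\infty$. \\[1mm]
$(ii)$ $V_\omega$ is locally bounded and $\bbE\|V_\omega\|^4_{L^\infty(Q)}<\infty$.
\end{hypothesis}

With the vector potential $A_\omega(x)=\int_0^1tB_\omega(tx)\times x\,dt$ we introduce the
self-adjoint \emph{Weyl operator}
\begin{equation}\label{1.1}
H_\omega=\sigma\cdot(-i\nabla-A_\omega)+V_\omega\quad\text{in }L^2(\bbR^3)^2.
\end{equation}
The matrix $V_\omega$ has the form $\varphi_\omega-\sigma\cdot a_\omega$. It thus comprises an
electric potential and a further, possibly rough, vector potential. Condition $(ii)$ admits the
usual alloy-type and Poisson potentials, as well as Gaussian fields with continuous paths. The
mean magnetic field and the trace per unit volume are
\begin{equation}\label{1.2}
b\coloneqq\bbE\int_QB_\omega(x)\,d^3x,\qquad
\cT(K)\coloneqq\bbE\tr(\chi_QK_\omega\chi_Q).
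\end{equation}

\begin{theorem}\label{t1.2}
Assume Hypothesis \ref{h1.1}. Then for all bounded Borel sets $I\subset\bbR$,
\begin{equation}\label{1.3}
\cT\big(\sigma_jE^{\ac}_H(I)\big)=\frac{b_j}{4\pi^2}\,|I|,\qquad
\cT\big(\sigma_jE^{\sing}_H(I)\big)=0,\qquad j\in\{1,2,3\},
\end{equation}
and hence
\begin{equation}\label{1.4}
\cT\big(E^{\ac}_H(I)\big)\geq\frac{|b|}{4\pi^2}\,|I|.
\end{equation}
If $b\neq0$, then almost surely $E^{\ac}_{H_\omega}(I)\neq0$ for every Borel set $I$ with
$|I|>0$. In particular, $\spec_{\ac}(H_\omega)=\bbR$ almost surely.
\end{theorem}

The constant in \eqref{1.4} cannot be improved (Remark \ref{r7.2}). The massless Dirac operator
with electric and magnetic potentials contains \eqref{1.1} as a direct summand, so it is covered
as well. Supersymmetry transfers the result to massive and to nonrelativistic particles.

\begin{corollary}\label{c1.3}
Assume Hypothesis \ref{h1.1} with $b\neq0$ and $V_\omega=-\sigma\cdot a_\omega$, and let
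$m\geq0$. Consider the Pauli and Dirac operators
\[
\mathcal P_\omega=H_\omega^2=\big[\sigma\cdot(-i\nabla-A_\omega-a_\omega)\big]^2,\qquad
\mathcal D_\omega=\begin{pmatrix}m&H_\omega\\H_\omega&-m\end{pmatrix}.
\]
Then, almost surely,
\[
\spec_{\ac}(\mathcal P_\omega)=[0,\infty),\qquad
\spec_{\ac}(\mathcal D_\omega)=(-\infty,-m]\cup[m,\infty).
\]
Moreover, $\cT\big(E^{\ac}_{\mathcal P}([0,\lambda])\big)\geq|b|\lambda^{1/2}/(2\pi^2)$ for all
$\lambda\geq0$.
\end{corollary}

The idea we borrow from \cite{GW16} is the following. One takes the internal trace over the spinor
indices and inserts a spatial cut-off. Commutators with multiplication operators then drop out of
a resolvent regularized trace, which ends up depending on the spectral parameter in an explicit
way. It may therefore be evaluated for large values of that parameter, where a Neumann expansion
is available and the traces of the Dirac algebra leave a single term. We apply this to the
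\emph{current}
\[
c_H(I)\coloneqq\cT(\sigma_3E_H(I))
\]
in place of an index. The proof has three steps.
\\[1mm]
{\bf Step $\boldsymbol{(1)}$: The current is rigid.}
The velocity $\sigma_3$, restricted to a slab, is the commutator of $H$ with a switch function of
$x_3$. The cut-off trace of a commutator with this function vanishes
(cf.\ \cite[Proposition~5.5]{GW16}). It follows that $c_H$ depends neither on the potential nor
on shifts of the energy. Thus $c_H(I)=\kappa|I|$ for a constant $\kappa$.
\\[1mm]
{\bf Step $\boldsymbol{(2)}$: Computing $\kappa$.}
For $V=0$, Step $(1)$ yields
\[
f(z)\coloneqq\cT\big(\sigma_3(H^2+z)^{-2}\big)=(\pi/2)\,\kappa\,z^{-3/2},\quad z>0.
\]
This is our counterpart of the law $f(z)=f(0)(1+z)^{-n/2}$ in \cite[Theorem~7.1]{GW16}.
Expanding the resolvent as $z\to\infty$ gives $\kappa=b_3/(4\pi^2)$.
\\[1mm]
{\bf Step $\boldsymbol{(3)}$: The singular spectrum carries no current.}
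Steps $(1)$ and $(2)$ say nothing yet about the spectral type, since an averaged spectral measure
can be absolutely continuous although almost every realization has pure point spectrum. The gap is
closed by Theorem \ref{t3.5}. If a bounded covariant operator has singular spectrum in almost
every realization, then its commutators with bounded covariant operators have vanishing trace per
unit area, whenever that trace is defined.

\smallskip

We turn to earlier work. Absolutely continuous spectrum has been proved for the Anderson model on
trees \cite{Kl98}, \cite{AW13}, for Dirac operators with decaying potentials \cite{De04}, and for
planar random magnetic fields that are constant in one direction \cite{LWW06}. Topological
arguments give \emph{dynamical} delocalization in the bulk of two-dimensional Hall systems
\cite{GKS07}, \cite{PRR26}, and they exclude localization of boundary states in higher dimensions
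\cite{PS16}. They do not determine the spectral type.

Closest to Theorem \ref{t1.2} are results for systems that are effectively one-dimensional: edge
states of Hall systems \cite{DP99}, \cite{FGW00}, and Dirac operators with finitely many channels
\cite{SS10}. In particular, Asch, Bourget, and Joye \cite{ABJ20} and Bols and Werner \cite{BW22}
deduce absolutely continuous spectrum from a nonzero index. They need the current through a cross
section to be of trace class. This fails when the cross section is an infinite plane, as it is
here. To the best of our knowledge, absolutely continuous spectrum was not known for the operators
in Theorem \ref{t1.2} and Corollary \ref{c1.3}, not even for weak disorder.

The value of the total current is familiar in physics as the chiral magnetic effect \cite{Vi80},
\cite{NN83}, and Weyl fermions are expected to resist localization (see, e.g., \cite{AB16}). The
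starting point of Step $(3)$ is the fact, due to Carey and Pincus \cite{CP76} and Voiculescu
\cite{Vo79} (see also \cite[Sect.~6]{Vo18}), that a single operator with singular spectrum has
finite-rank approximate units whose commutators are small in trace norm. We show how to merge
infinitely many of these into a covariant one. Scattering theory in semifinite von Neumann
algebras \cite{LSSW18} is related, but is not used.

We do not claim that the spectrum is \emph{purely} absolutely continuous. The method gives no
absolutely continuous spectrum if $b=0$, or if a scalar potential is added to $\mathcal P_\omega$.

Section \ref{s2} fixes the notation. Section \ref{s3} contains the abstract result behind Step
$(3)$, and Section \ref{s4} the trace class estimates. Steps $(1)$ and $(2)$ are carried out for
bounded potentials in Sections \ref{s5} and \ref{s6}. Theorem \ref{t1.2} and Corollary \ref{c1.3}
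are proved in Section \ref{s7}. Section \ref{s8} treats surface states.

\section{Notational Conventions}\label{s2}

Hilbert spaces are complex and separable, and the identity operator is written as $1$. The
Schatten--von Neumann classes are denoted by $\cB_p$, their norms by $\|\cdot\|_p$, and the
operator norm by $\|\cdot\|$. The symbol $\tr$ stands for the Hilbert space trace, and $\tr_N$ for
the internal trace over $\bbC^N$. We use two standard facts (see \cite[Chs.~2, 3]{Si05}). First,
$\tr(KS)=\tr(SK)$ for bounded $K,S$ whenever both products belong to $\cB_1$. Second,
$\tr(KS_n)\to\tr(KS)$ if $K\in\cB_1$ and $S_n\to S$ strongly.

The spectral measure of a self-adjoint operator $H$ is $E_H=E_H^{\ac}+E_H^{\sing}$. The singular
part includes the point spectrum. For a measurable family $H_\omega$, the projections
$E^{\ac}_{H_\omega}(I)$ and $E^{\sing}_{H_\omega}(I)$ are weakly measurable in $\omega$
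\cite[Ch.~V]{CL90}.

Lebesgue measure is written as $|I|$, and $\chi_X$ is the characteristic function of $X$. We
identify functions with multiplication operators and usually suppress $\omega$. Constants $C$ do
not depend on $\omega$.

\section{Functional Analytic Preliminaries}\label{sec:prel}\label{s3}

A \emph{field} in a Hilbert space $\cH$ is a weakly measurable map $K\colon\Omega\to\cB(\cH)$ with
$\sup_\omega\|K(\omega)\|<\infty$. We write $\|K\|$ for this supremum when no confusion can arise.

\begin{hypothesis}\label{h3.1}
Let $\Gamma=\bbZ^r$, $r\geq0$, act on $(\Omega,\bbP)$ by measure preserving maps $T_y$. Let $U_y$,
$y\in\Gamma$, be unitary fields such that $U_y(T_{y'}\omega)U_{y'}(\omega)$ is a scalar multiple
of $U_{y+y'}(\omega)$. Define the translates of a field $K$ by
\[
K^y(\omega)\coloneqq U_y(\omega)^*K(T_y\omega)U_y(\omega).
\]
Suppose that there are nonrandom orthogonal projections $P_\ell$, $\ell\in\bbN$, converging
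strongly to $1$, such that for each $\ell$ one has $P_\ell P_\ell^y=0$ for all but finitely many
$y\in\Gamma$.
\end{hypothesis}

One has $(K^y)^{y'}=K^{y+y'}$ and $(KS)^y=K^yS^y$.

\begin{definition}\label{d3.2}
A field $K$ is called \emph{covariant} if $K^y=K$ for all $y\in\Gamma$, and \emph{integrable} if
$\bbE\|K\|_1<\infty$. It is called \emph{summable} if the sums $\sum_{y\in X}K^y(\omega)$ over
finite sets $X\subset\Gamma$ are bounded uniformly in $X$ and $\omega$, and converge strongly as
$X\uparrow\Gamma$. The limit is a covariant field, denoted by $K^\Sigma$.
\end{definition}

Summable fields form a vector space. If $K$ is summable and $Y,Z$ are covariant, then $YKZ$ is
summable and $(YKZ)^\Sigma=YK^\Sigma Z$. Every field with $S=P_\ell SP_\ell$ is summable. Indeed,
for large $q\in\bbN$ the translates belonging to one coset of $q\Gamma$ act in mutually orthogonal
subspaces.

The next lemma is the usual cyclicity of the trace per unit volume, also known as the mass
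transport principle.

\begin{lemma}\label{l3.3}
Assume Hypothesis \ref{h3.1}, and let $K$ and $S$ be integrable and summable. Then
\[
\bbE\tr(KS^\Sigma)=\bbE\tr(K^\Sigma S).
\]
\end{lemma}
\begin{proof}
Since $T_y$ preserves $\bbP$, one has
$\bbE\tr(KS^y)=\bbE\tr((KS^y)^{-y})=\bbE\tr(K^{-y}S)$. Sum over $y\in[-n,n]^r$ and let
$n\to\infty$. The two integrands converge pointwise and are dominated by $C\|K\|_1$ and
$C\|S\|_1$, respectively.
\end{proof}

We shall need an explicit form of the approximate units of \cite{CP76}, \cite{Vo79}.

\begin{lemma}\label{l3.4}
Let $h$ be a bounded self-adjoint operator with $E_h^{\ac}=0$, let $e$ be a unit vector, and let
$\varepsilon>0$, $n\in\bbN$. Call a half-open dyadic interval $I$ of length $2^{-n}$ heavy if
$\|E_h(I)e\|^2\geq2^{-n}/\varepsilon$. Let $p$ be the orthogonal projection onto the span of the
vectors $E_h(I)e$ with $I$ heavy. Then
\[
\tr(p)\leq\varepsilon2^n,\qquad\|[p,h]\|_1\leq\varepsilon,\qquad
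\lim_{n\to\infty}\|(1-p)e\|=0.
\]
\end{lemma}
\begin{proof}
The measure $\mu=\|E_h(\cdot)e\|^2$ has mass one, so there are at most $\varepsilon2^n$ heavy
intervals. If $u\in\ran(E_h(I))$ is a unit vector and $t$ is the midpoint of $I$, then the
commutator of $h$ with the projection onto $u$ has trace norm at most $2\|(h-t)u\|\leq2^{-n}$.
Summing over the heavy intervals gives the second claim.

Next, $\|(1-p)e\|^2$ is the total $\mu$-mass of the intervals that are not heavy. Let $\alpha>0$.
As $\mu$ is singular, there are a compact set $X$ and an open set $O\supset X$ with
$\mu(\bbR\backslash X)<\alpha$ and $|O|<\alpha$. For large $n$, all dyadic intervals of length
$2^{-n}$ that meet $X$ lie in $O$. Those among them that are not heavy have total mass at most
$\alpha/\varepsilon$. Hence $\limsup_n\|(1-p)e\|^2\leq\alpha+\alpha/\varepsilon$, and $\alpha$ was
arbitrary.
\end{proof}

\begin{theorem}\label{t3.5}
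Assume Hypothesis \ref{h3.1}. Let $h$ and $\vartheta$ be covariant self-adjoint fields with
$E^{\ac}_{h(\omega)}=0$ for all $\omega$. Suppose that
\[
i[h,\vartheta]=K^\Sigma
\]
for an integrable and summable field $K$. Then $\bbE\tr(K)=0$.
\end{theorem}
\begin{proof}
Fix an orthonormal basis $\{e_j\}_{j\in\bbN}$ of $\cH$, numbers $m,n,\ell\in\bbN$, and
$\varepsilon,\delta>0$. Let $p_j(\omega)$ be the projection of Lemma \ref{l3.4} for $h(\omega)$
and $e_j$. Its explicit definition shows that it is measurable. Put
\[
S\coloneqq P_\ell\Big(\sum_{j=1}^mp_j\Big)P_\ell,\qquad R\coloneqq(\delta+S^\Sigma)^{-1}.
\]
The field $S$ is nonnegative and summable, and $\|S\|_1\leq m\varepsilon2^n$. The field $R$ is
covariant, and $0\leq\delta R\leq1$. We estimate the two terms in
\begin{equation}\label{3.1}
\bbE\tr(K)=\bbE\tr(KS^\Sigma R)+\bbE\tr(K\,\delta R).
\end{equation}

For the first term, Lemma \ref{l3.3} applied to $K$ and $SR$ gives
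\[
\bbE\tr(KS^\Sigma R)=i\,\bbE\tr([h,\vartheta]SR)=i\,\bbE\tr(\vartheta[SR,h]).
\]
Since $[R,h]=-R[S,h]^\Sigma R$, one has $[SR,h]=[S,h]R-SR[S,h]^\Sigma R$. A second application of
Lemma \ref{l3.3}, now to $R\vartheta SR$ and $[S,h]$, yields
\begin{align*}
\bbE\tr(KS^\Sigma R)
&=i\,\bbE\tr(R\vartheta[S,h])-i\,\bbE\tr(R\vartheta S^\Sigma R[S,h])\\
&=i\delta\,\bbE\tr(R\vartheta R[S,h]).
\end{align*}
As $\ell\to\infty$, $S$ converges to $\sum_jp_j$ in trace norm for each $\omega$. By dominated
convergence and Lemma \ref{l3.4},
\begin{equation}\label{3.2}
\limsup_{\ell\to\infty}\big|\bbE\tr(KS^\Sigma R)\big|\leq m\varepsilon\|\vartheta\|/\delta.
\end{equation}

For the second term, let $N_m$ be the projection onto the span of $e_1,\dots,e_m$. Since
$(\delta R)^2\leq\delta R$,
\begin{equation}\label{3.3}
|\tr(K\,\delta R)|\leq\|K(1-N_m)\|_1+\|K\|_1\Big(\sum_{j=1}^m(e_j,\delta Re_j)\Big)^{1/2}.
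\end{equation}
All translates of $S$ are nonnegative. Hence $S^\Sigma\geq P_\ell p_jP_\ell$, and so
$R\leq(\delta+P_\ell p_jP_\ell)^{-1}$. Consequently,
\[
\limsup_{\ell\to\infty}(e_j,\delta Re_j)\leq(e_j,\delta(\delta+p_j)^{-1}e_j)
\leq\delta+\|(1-p_j)e_j\|^2.
\]
We let first $\ell\to\infty$ and then $n\to\infty$. The right-hand side of \eqref{3.3} is
dominated by $(1+m^{1/2})\|K\|_1$. Thus \eqref{3.1}--\eqref{3.3} and Lemma \ref{l3.4} imply
\[
|\bbE\tr(K)|\leq m\varepsilon\|\vartheta\|/\delta+\bbE\|K(1-N_m)\|_1+(m\delta)^{1/2}\,\bbE\|K\|_1.
\]
It remains to let $\varepsilon\to0$, $\delta\to0$, and $m\to\infty$, in this order.
\end{proof}

The last lemma of this section turns a bound in the mean into an almost sure statement.

\begin{lemma}\label{l3.6}
Let $H_\omega$ be a measurable family of self-adjoint operators, and let $\{T_y\}$ be an ergodic,
measure preserving action of a countable group such that $H_{T_y\omega}$ is unitarily equivalent
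to $H_\omega$. Let $\chi$ be an orthogonal projection, $\Lambda\subseteq\bbR$ an open interval, and
$c>0$. Suppose that
\[
c|I|\leq\bbE\tr\big(\chi E^{\ac}_{H}(I)\chi\big)<\infty
\]
for all Borel sets $I$ with compact closure in $\Lambda$. Then almost surely
$E^{\ac}_{H_\omega}(I)\neq0$ for every Borel set $I\subseteq\Lambda$ with $|I|>0$.
\end{lemma}
\begin{proof}
Almost surely, $\tr(\chi E^{\ac}_{H_\omega}(\cdot)\chi)$ is a locally finite, absolutely
continuous measure on $\Lambda$. The upper limit of its dyadic averages is a jointly measurable
density $\rho(\omega,\lambda)$. By hypothesis, $\bbE\rho(\cdot,\lambda)\geq c$ for a.e.\
$\lambda\in\Lambda$. For such $\lambda$, the event that $\rho(T_y\omega,\lambda)>0$ for some $y$
is invariant and has positive probability. It therefore has probability one.

By Fubini's theorem, for almost every $\omega$ the sets
$\{\lambda\,|\,\rho(T_y\omega,\lambda)>0\}$ cover $\Lambda$ up to a null set. If $|I|>0$, it
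follows that $E^{\ac}_{H_{T_y\omega}}(I)\neq0$ for some $y$. The same then holds for $H_\omega$.
\end{proof}

\section{Weyl Operators and Trace Class Estimates}\label{s4}

In Sections \ref{s4}--\ref{s7} we assume Hypothesis \ref{h1.1} and abbreviate
\[
\Pi\coloneqq-i\nabla-A,\qquad H_0\coloneqq\sigma\cdot\Pi,\qquad H=H_0+V.
\]
For locally bounded $V=V^*$, local elliptic regularity shows that the maximal domain of $H$
consists of all $\psi\in L^2\cap H^1_{\mathrm{loc}}$ with $H\psi\in L^2$. A bounded scalar
Lipschitz function $\eta$ preserves this domain, and
\begin{equation}\label{4.1}
i[H,\eta]=\sigma\cdot\nabla\eta.
\end{equation}
Cutting off with $\eta(\cdot/\ell)$, $\ell\to\infty$, and mollifying, one sees that
$C_0^\infty(\bbR^3)^2$ is a core for the maximal operator. Hence $H$ is self-adjoint.

The operator $\Pi^2$ is essentially self-adjoint on $C_0^\infty$ \cite{LS81}, and $B$ is bounded.
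Therefore the identity
\begin{equation}\label{4.2}
H_0^2=\Pi^2-\sigma\cdot B
\end{equation}
holds in the sense of self-adjoint operators. We also recall the diamagnetic inequality
\cite{AHS78}: for $z>0$, the integral kernel of $(\Pi^2+z)^{-1}$ satisfies
\begin{equation}\label{4.3}
\big|(\Pi^2+z)^{-1}(x,x')\big|\leq\frac{e^{-\sqrt z|x-x'|}}{4\pi|x-x'|}.
\end{equation}

For $y\in\bbZ^3$ the vector field $A_\omega(\cdot+y)-A_{T_y\omega}$ has vanishing curl. It is the
gradient of a unique function $\phi_{y,\omega}$ with $\phi_{y,\omega}(0)=0$. The unitary operators
\[
(U_y(\omega)\psi)(x)\coloneqq e^{-i\phi_{y,\omega}(x)}\psi(x+y)
\]
satisfy $H_{T_y\omega}=U_y(\omega)H_\omega U_y(\omega)^*$. The operators
$U_y(T_{y'}\omega)U_{y'}(\omega)$ and $U_{y+y'}(\omega)$ involve the same translation and phase
functions with the same gradient, so they differ by a constant factor. Thus Hypothesis \ref{h3.1}
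holds with
\[
\Gamma\coloneqq\bbZ^2\times\{0\},\qquad P_\ell\coloneqq\chi_{[-\ell,\ell]^3}.
\]
Bounded Borel functions of $H$, the projections $E_H^{\sing}(I)$, bounded stationary
multiplication operators, and bounded functions of $x_3$ are covariant. We introduce
\begin{equation}\label{4.4}
\theta(x)\coloneqq\min\{\max\{x_3,0\},1\},\qquad J_Q\coloneqq\sigma_3\chi_Q,\qquad
J\coloneqq J_Q^\Sigma=i[H,\theta].
\end{equation}
The last equality follows from \eqref{4.1}.

\begin{lemma}\label{l4.1}
Let $\cK\subset\bbR^3$ be compact, let $\cK'$ be a compact neighborhood of $\cK$, and let
$m\in\{1,2,3,4\}$. Let $R_j=(H_0+V_j-z_j)^{-1}$, where $V_j=V_j^*$ is locally bounded and
$z_j\in\bbC\backslash\bbR$, and put $v=\max_j\|V_j\|_{L^\infty(\cK')}$. If $W_0,\dots,W_{m-1}$ are
bounded matrix-valued functions and $\supp(W_0)\subseteq\cK$, then
\begin{equation}\label{4.5}
\|W_0R_1W_1R_2\cdots W_{m-1}R_m\|_{4/m}\leq C(1+v)^m\prod_{j=0}^{m-1}\|W_j\|.
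\end{equation}
Here $C$ depends only on $\cK$, $\cK'$, $\beta$, and the $z_j$.
\end{lemma}
\begin{proof}
Choose $\eta\in C_0^\infty(\bbR^3)$, supported in the interior of $\cK'$, with $\eta=1$ on $\cK$.
By \eqref{4.2}, $(H_0^2+1)^{-1}\leq(1+\beta)(\Pi^2+1)^{-1}$. Hence \eqref{4.3} gives
\[
\|W_0(H_0-i)^{-1}\|_4^2\leq(1+\beta)\|W_0(\Pi^2+1)^{-1}W_0^*\|_2\leq C\|W_0\|^2.
\]
Moreover, the operator
\[
(H_0-i)\eta R_1=\eta+[H_0,\eta]R_1+(z_1-i-V_1)\eta R_1
\]
has norm at most $C(1+v)$. Since $W_0R_1=W_0(H_0-i)^{-1}(H_0-i)\eta R_1$, the case $m=1$ follows.

For $m\geq2$, put $Y=W_1R_2\cdots W_{m-1}R_m$. From $\eta R_1=R_1\eta+R_1[H_0,\eta]R_1$ we obtain
\[
W_0R_1Y=W_0R_1\big(\eta Y+[H_0,\eta]R_1Y\big).
\]
Both terms in parentheses begin with a product of the form \eqref{4.5} with $m-1$ resolvents, and
with $\cK$ replaced by $\supp(\eta)$. Induction and H\"older's inequality complete the proof.
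\end{proof}

In particular, a product of bounded multiplication operators and at least four resolvents is of
trace class, with norm $O((1+v)^4)$, if its first or its last factor is a compactly supported
function. The second case follows by taking adjoints.

\section{Derivation of the Current Formula -- The Invariance Result}\label{s5}

For bounded Borel sets $I\subset\bbR$ let
\[
\nu_H(I)\coloneqq\cT(E_H(I)),\qquad c_H(I)\coloneqq\cT(\sigma_3E_H(I)).
\]
One has $|c_H(I)|\leq\nu_H(I)$. Lemma \ref{l4.1} and Hypothesis \ref{h1.1}\,$(ii)$ imply
\begin{equation}\label{5.1}
\int_\bbR(1+\lambda^2)^{-2}\,d\nu_H(\lambda)=\bbE\|\chi_Q(H-i)^{-2}\|_2^2<\infty.
\end{equation}
Let $\cG$ be the set of functions $g(\lambda)=\prod_{j=1}^{15}(\lambda-z_j)^{-1}$ with
$z_j\in\bbC\backslash\bbR$. The large number of factors is only a convenience. By the spectral
theorem,
\begin{equation}\label{5.2}
\int_\bbR g\,dc_H=\bbE\tr(J_Qg(H)),\quad g\in\cG.
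\end{equation}
These integrals determine $c_H$. Indeed, $\cG$ contains $(1+\lambda^2)^{-7}(\lambda-z)^{-1}$ for
all nonreal $z$, and a finite signed measure is determined by its Stieltjes transform.

\begin{proposition}\label{p5.1}
Let $V$ and $W$ be stationary Hermitian matrix potentials that are bounded uniformly in $x$ and
$\omega$. Then $c_{H_0+V+W}=c_{H_0+V}$.
\end{proposition}
\begin{proof}
Fix $g\in\cG$. For $s\in\bbR$ put $H_s=H_0+V+sW$, $R_j=(H_s-z_j)^{-1}$, and
\[
G_j^-\coloneqq R_1\cdots R_j,\qquad G_j^+\coloneqq R_j\cdots R_{15},\qquad 1\leq j\leq15.
\]
Apply the resolvent identity twice to $g(H_{s+t})-g(H_s)$. The remainder is $t^2$ times a finite
sum of products of resolvents and factors $W$. After multiplication by $J_Q$, Lemma \ref{l4.1}
bounds these products in trace norm, uniformly in $\omega$ and $|t|\leq1$. Therefore
\begin{equation}\label{5.3}
\frac{d}{ds}\,\bbE\tr(J_Qg(H_s))=-\sum_{j=1}^{15}\bbE\tr(J_QG_j^-WG_j^+).
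\end{equation}
We show that the right-hand side vanishes.

The resolvents commute, and $i[R_j,\theta]=-R_jJR_j$ by \eqref{4.4}. Hence
\[
i[g(H_s),\theta]=-\sum_{j=1}^{15}G_j^+JG_j^-.
\]
Let $\chi_n$ be the characteristic function of $[0,1)^2\times[-n,n]$. The operator
$\chi_nWg(H_s)$ is of trace class, and $\theta$ commutes with $\chi_nW$. Thus
$\tr(\chi_nW[g(H_s),\theta])=0$, that is,
\begin{equation}\label{5.4}
\sum_{j=1}^{15}\tr\big(\chi_nWG_j^+J_Q^\Sigma G_j^-\big)=0.
\end{equation}

Next we claim that
\begin{equation}\label{5.5}
\bbE\tr\big(\chi_nWG_j^+J_Q^\Sigma G_j^-\big)=\bbE\tr\big(\chi_n^\Sigma WG_j^+J_QG_j^-\big).
\end{equation}
One of $G_j^\pm$ has at least eight factors. Write it as $G'G''$, with at least four resolvents
in each of $G'$ and $G''$.
If $G_j^+=G'G''$, apply Lemma \ref{l3.3} to $K=\chi_nWG'$ and $S=G''J_QG_j^-$.
If $G_j^-=G'G''$, use cyclicity of the trace and apply it to $K=G''\chi_nW$ and $S=G_j^+J_QG'$.
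In both cases $K$ and $S$ are summable, and they are integrable by Lemma \ref{l4.1}. This proves
\eqref{5.5}.

The field $G_j^+J_QG_j^-$ is integrable, and $\chi_n^\Sigma=\chi_{\{|x_3|\leq n\}}$ tends strongly
to $1$. As $n\to\infty$, the right-hand side of \eqref{5.5} therefore converges to
\[
\bbE\tr(WG_j^+J_QG_j^-)=\bbE\tr(J_QG_j^-WG_j^+).
\]
By \eqref{5.4}, the derivative \eqref{5.3} is zero. The assertion now follows from \eqref{5.2}.
\end{proof}

\begin{corollary}\label{c5.2}
There is $\kappa\in\bbR$ such that $c_{H_0+V}(I)=\kappa|I|$ for all uniformly bounded stationary
$V=V^*$ and all bounded Borel sets $I$.
\end{corollary}
\begin{proof}
Proposition \ref{p5.1} gives $c_{H_0+V}=c_{H_0}$. Choosing for $W$ a real constant shows that
$c_{H_0}$ is invariant under translations of $\bbR$. Being locally finite, it is a multiple of
Lebesgue measure.
\end{proof}

\section{Derivation of the Current Formula -- Large Spectral Parameters}\label{s6}

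\begin{proposition}\label{p6.1}
The constant in Corollary \ref{c5.2} equals $b_3/(4\pi^2)$.
\end{proposition}
\begin{proof}
By \eqref{5.1} and Corollary \ref{c5.2},
\begin{equation}\label{6.1}
f(z)\coloneqq\cT\big(\sigma_3(H_0^2+z)^{-2}\big)
=\kappa\int_\bbR\frac{d\lambda}{(\lambda^2+z)^2}=\frac{\pi\kappa}{2}\,z^{-3/2},\quad z>0.
\end{equation}
We compute the left-hand side as $z\to\infty$. Put
\[
G=(H_0^2+z)^{-1},\qquad R=(\Pi^2+z)^{-1},\qquad R_0=(-\Delta+z)^{-1},\qquad Z=\sigma\cdot B.
\]
These three resolvents have norm at most $1/z$, and $R$, $R_0$ act as scalars on $\bbC^2$. The
convolution kernels of $R_0$ and $R_0^2$ are
\[
r_1(x)=\frac{e^{-\sqrt z|x|}}{4\pi|x|},\qquad r_2(x)=\frac{e^{-\sqrt z|x|}}{8\pi\sqrt z}.
\]
Together with \eqref{4.3} this gives
\begin{equation}\label{6.2}
\|R^k\chi_Q\|_2+\|R_0^k\chi_Q\|_2\leq Cz^{(3/4)-k},\quad k\in\{1,2\}.
\end{equation}

By \eqref{4.2}, $G=R+RZR+RZGZR$. Differentiating with respect to $z$ yields
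\[
G^2=R^2+R^2ZR+RZR^2+\big(R^2ZGZR+RZG^2ZR+RZGZR^2\big).
\]
By \eqref{6.2}, the terms in parentheses contribute $O(z^{-5/2})$ to $f(z)$. Since
$\tr_2(\sigma_3)=0$ and $\tr_2(\sigma_3Z)=2B_3$, we obtain
\begin{equation}\label{6.3}
f(z)=4\operatorname{Re}\bbE\,t_\omega(z)+O(z^{-5/2}),\qquad
t_\omega(z)\coloneqq\tr_{L^2(\bbR^3)}\big(\chi_QR^2B_3R\chi_Q\big).
\end{equation}
Again by \eqref{6.2}, $|t_\omega(z)|\leq Cz^{-3/2}$ uniformly in $\omega$. It is thus enough to
find the limit of $z^{3/2}t_\omega(z)$ for fixed $\omega$.

Let $\eta\in C_0^\infty(\bbR^3)$ equal one near $\overline Q$, and put $w=-i\nabla\eta-A\eta$.
Then, as an identity between differential operators,
\[
M\coloneqq\Pi^2\eta+\eta\Delta=2\,\Pi\cdot w+A\cdot w+i\Div w.
\]
The functions $w$ and $A\cdot w+i\Div w$ are smooth and compactly supported, and $R\Pi_j$ extends
to an operator of norm at most $z^{-1/2}$. Hence $RM$ extends to an operator of norm
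$O_\omega(z^{-1/2})$. The identity $\eta R_0-R\eta=RMR_0$ and its derivative with respect to $z$
give
\begin{align*}
(R-R_0)\chi_Q&=(\eta-1)R_0\chi_Q-RMR_0\chi_Q,\\
(R^2-R_0^2)\chi_Q&=(\eta-1)R_0^2\chi_Q-R^2MR_0\chi_Q-RMR_0^2\chi_Q.
\end{align*}
The terms containing $\eta-1$ are exponentially small in $\sqrt z$ in the Hilbert--Schmidt norm.
By \eqref{6.2}, the left-hand sides therefore have $\cB_2$-norms $O_\omega(z^{-3/4})$ and
$O_\omega(z^{-7/4})$, respectively. It follows that
\[
t_\omega(z)=\tr\big(\chi_QR_0^2B_3R_0\chi_Q\big)+O_\omega(z^{-2})
=\int_Q\big((r_1r_2)*B_3\big)(x)\,d^3x+O_\omega(z^{-2}).
\]
The function $32\pi z^{3/2}r_1r_2$ is nonnegative, has integral one, and concentrates at the
origin as $z\to\infty$. Hence
\[
\lim_{z\to\infty}z^{3/2}t_\omega(z)=\frac1{32\pi}\int_QB_3(x)\,d^3x.
\]
By dominated convergence and \eqref{6.3}, $z^{3/2}f(z)\to b_3/(8\pi)$. Comparison with \eqref{6.1}
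gives $\kappa=b_3/(4\pi^2)$.
\end{proof}

\section{The Proof of Theorem \ref{t1.2} and Some Consequences}\label{s7}

We first remove the assumption that $V$ is bounded.

\begin{proposition}\label{p7.1}
Assume Hypothesis \ref{h1.1}. Then $c_H(I)=b_3|I|/(4\pi^2)$ for all bounded Borel sets $I$.
\end{proposition}
\begin{proof}
Let $V_n(x)=V(x)$ if $\|V(x)\|\leq n$, and $V_n(x)=0$ otherwise. Put $H^{(n)}=H_0+V_n$. Fix
$g\in\cG$, and denote the resolvents of $H$ and $H^{(n)}$ at $z_j$ by $R_j$ and $R_j'$. Let $v$ be
the $L^\infty$-norm of $V$ on a fixed compact neighborhood of $\overline Q$, so that
$\bbE(v^4)<\infty$.

Choose $\eta_\ell\in C_0^\infty(\bbR^3)$ with $\eta_\ell=1$ on $Q$ and
$\|\nabla\eta_\ell\|_{L^\infty}\leq1/\ell$. For fixed $\omega$ and $\ell$, one has $V_n=V$ a.e.\
on $\supp(\eta_\ell)$ as soon as $n$ is large. Then
$H\eta_\ell-\eta_\ell H^{(n)}=[H_0,\eta_\ell]$, and so
\[
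g(H)\eta_\ell-\eta_\ell g(H^{(n)})
=-\sum_{j=1}^{15}R_1\cdots R_j[H_0,\eta_\ell]R_j'\cdots R_{15}'.
\]
Multiplying by $\chi_Q$ from both sides and using Lemma \ref{l4.1}, we find
\[
\limsup_{n\to\infty}\big\|\chi_Q\big(g(H)-g(H^{(n)})\big)\chi_Q\big\|_1\leq C(1+v)^4/\ell.
\]
As $\ell$ is arbitrary, $\tr(J_Qg(H^{(n)}))\to\tr(J_Qg(H))$. These traces are dominated by
$C(1+v)^4$, so their expectations converge as well. The claim follows from \eqref{5.2}, Corollary
\ref{c5.2}, and Proposition \ref{p6.1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.2}]
Let $I$ be a bounded Borel set. Put $F=E_H^{\sing}(I)$ and
\[
h\coloneqq HF,\qquad\vartheta\coloneqq F\theta F,\qquad K\coloneqq FJ_QF.
\]
Then $h$ and $\vartheta$ are covariant self-adjoint fields. The operator $h$ has singular spectrum
on $\ran(F)$ and vanishes on $\ker(F)$, so $E_h^{\ac}=0$. The field $K$ is summable. It is
integrable since
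\[
\bbE\|K\|_1\leq\bbE\|F\chi_Q\|_2^2\leq\nu_H(I)<\infty.
\]
As $\ran(F)\subset\dom(H)$, \eqref{4.4} gives $i[h,\vartheta]=FJF=K^\Sigma$. By Theorem
\ref{t3.5},
\[
\cT\big(\sigma_3E_H^{\sing}(I)\big)=\bbE\tr(K)=0.
\]
Subtracting this from the formula in Proposition \ref{p7.1} proves \eqref{1.3} for $j=3$. The
cases $j=1,2$ follow by a cyclic permutation of the coordinates and of the Pauli matrices.

If $b\neq0$, multiply the first identity in \eqref{1.3} by $b_j/|b|$ and sum over $j$. Since
$\|\sigma\cdot b\|=|b|$ and $\chi_QE_H^{\ac}(I)\chi_Q\geq0$, this yields \eqref{1.4}. The
remaining assertions follow from Lemma \ref{l3.6}, applied to the action of $\bbZ^3$ with
$\chi=\chi_Q$ and $\Lambda=\bbR$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1.3}]
Diagonalizing the matrix $\left(\begin{smallmatrix}m&\lambda\\\lambda&-m\end{smallmatrix}\right)$
in the spectral representation of $H$ shows that $\mathcal D$ is unitarily equivalent to
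$(H^2+m^2)^{1/2}\oplus\big(-(H^2+m^2)^{1/2}\big)$. Under the maps $\lambda\mapsto\lambda^2$ and
$\lambda\mapsto(\lambda^2+m^2)^{1/2}$, images and preimages of null sets are null sets. Hence $H$,
$H^2$, and $(H^2+m^2)^{1/2}$ have the same absolutely continuous subspace, and the statements on
the spectra follow from Theorem \ref{t1.2}. The lower bound is \eqref{1.4} with
$I=[-\lambda^{1/2},\lambda^{1/2}]$.
\end{proof}

\begin{remark}\label{r7.2}
$(i)$ Let $B=(0,0,b_3)$ be constant and $V=0$. In the interval $\lambda^2<2|b_3|$ only the lowest
Landau level contributes to the spectrum. It has $|b_3|/(2\pi)$ states per unit area, and $H$ acts
on it as $\mp i\partial_3$. Thus equality holds in \eqref{1.4} for all subsets of this interval.
In other words, no stationary disorder can push the absolutely continuous density of states below
that of the lowest Landau level.
\\[1mm]
$(ii)$ The proof of \eqref{1.3} for $j=3$ uses stationarity only under $\bbZ^2\times\{0\}$,
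provided the moment condition in Hypothesis \ref{h1.1}\,$(ii)$ is imposed on every compact set.
\hfill$\diamond$
\end{remark}

\section{Surface States of Disordered Hall Insulators}\label{s8}

Theorem \ref{t3.5} applies whenever a current per unit area is known. We illustrate this with the
surface of a Hall insulator, which for $d=3$ is the chiral metal of \cite{CD95}, \cite{BF96}.

\begin{hypothesis}\label{h8.1}
Let $d\geq2$ and $H_\omega=H_{\mathrm{per}}+V_\omega$ in $\ell^2(\bbZ^d)^N$. Here
$H_{\mathrm{per}}$ is self-adjoint, translation invariant, and of finite range. The $V_\omega(x)$,
$x\in\bbZ^d$, are independent, identically distributed Hermitian matrices whose law has compact
convex support. Let $\Lambda$ be an open interval that almost surely does not meet
$\spec(H_\omega)$.
\end{hypothesis}

Let $P=E_H((-\infty,\mu])$ with $\mu\in\Lambda$, let $X_j$ be the position operators, and put
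\[
\mathrm{Ch}\coloneqq2\pi i\,\bbE\tr_N\big((P[[X_1,P],[X_d,P]])(0,0)\big).
\]
Denote by $\widehat H_\omega$ the compression of $H_\omega$ to the half-space $\{x_d\geq0\}$, and
by $L$ the half-line $\{(0,\dots,0,n)\,|\,n\geq0\}$. We use the bulk-boundary correspondence of
\cite{KRS02} and \cite[Chs.~5, 7]{PS16} in the following form. For $g\in C_0^\infty(\Lambda)$, the
matrix elements of $g(\widehat H)$ decay faster than any power of the distance to the boundary,
uniformly in $\omega$, and
\begin{equation}\label{8.1}
\bbE\sum_{x\in L}\tr_N\big((i[\widehat H,X_1]g(\widehat H))(x,x)\big)
=\pm\frac{\mathrm{Ch}}{2\pi}\int_\bbR g(\lambda)\,d\lambda.
\end{equation}
The sign is fixed by the orientation and plays no role below.

\begin{theorem}\label{t8.2}
Assume Hypothesis \ref{h8.1} and $\mathrm{Ch}\neq0$. Then almost surely
$E^{\ac}_{\widehat H_\omega}(I)\neq0$ for every Borel set $I\subseteq\Lambda$ with $|I|>0$. In
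particular, $\Lambda\subseteq\spec_{\ac}(\widehat H_\omega)$.
\end{theorem}

For $d=2$ this is known \cite{BW22}; the point here is $d\geq3$.

\begin{proof}
Let $I$ be a Borel set with compact closure in $\Lambda$, and let $F$ be one of the projections
$E_{\widehat H}(I)$, $E^{\ac}_{\widehat H}(I)$, $E^{\sing}_{\widehat H}(I)$. Choose a nonnegative
$g\in C_0^\infty(\Lambda)$ with $g\geq\chi_I$. Since $F\leq g(\widehat H)$, one has
$\bbE\|F\chi_L\|_2^2<\infty$. Put
\[
c(F)\coloneqq\bbE\sum_{x\in L}\tr_N\big((i[\widehat H,X_1]F)(x,x)\big).
\]
The finite range of $\widehat H$, the Cauchy--Schwarz inequality, and stationarity along the
boundary give
\begin{equation}\label{8.2}
|c(F)|\leq C\,\bbE\tr(\chi_LF\chi_L).
\end{equation}
So $I\mapsto c(E_{\widehat H}(I))$ is a locally finite measure on $\Lambda$. By \eqref{8.1}, it
equals $\pm\mathrm{Ch}\,|I|/(2\pi)$.

Now let $F=E^{\sing}_{\widehat H}(I)$. Hypothesis \ref{h3.1} holds for the group
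$\Gamma=\bbZ^{d-2}$ of translations in $x_2,\dots,x_{d-1}$, with $P_\ell$ the characteristic
function of a cube. Let $\theta=\chi_{\{x_1\geq0\}}$, let $\chi$ be the characteristic function of
$\{x_2=\dots=x_{d-1}=0\}$, and put
\[
h=\widehat HF,\qquad\vartheta=F\theta F,\qquad K=F\chi\,i[\widehat H,\theta]F.
\]
Then $K$ is summable and $K^\Sigma=i[h,\vartheta]$. The operator $\chi[\widehat H,\theta]$ acts
within finitely many translates of $L$, so $K$ is integrable. By Theorem \ref{t3.5},
\[
0=\bbE\tr(K)=\bbE\sum_{x,x'}\chi(x)\big(\theta(x')-\theta(x)\big)
\tr_N\big(i\widehat H(x,x')F(x',x)\big).
\]
The expectation of the last trace is invariant under a common shift of $x$ and $x'$ in the first
direction. Summing $\theta(x')-\theta(x)$ over all these shifts gives $x_1'-x_1$. Hence the
right-hand side equals $c(F)$, and $c(F)=0$.

It follows that $|c(E^{\ac}_{\widehat H}(I))|=|\mathrm{Ch}|\,|I|/(2\pi)$. In view of \eqref{8.2},
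Lemma \ref{l3.6} applies to the projection $\chi_L$ and to the translations along the boundary,
which act ergodically.
\end{proof}

\end{document}
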